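# The Bohigas–Giannoni–Schmit Conjecture for Generic Kicked Maps of Finite Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a kicked map of the torus $\mathbb T^{2d}$ with potential $V$, and its standard quantization. We prove that for almost every $V$ of class $C^s$, where $s\ge1$ and $d>16s(s-1)$, the local statistics of the eigenphases converge to those of the GOE in the semiclassical limit. The classical map is held fixed, and no ensemble average is taken. The result applies to Anosov maps. To our knowledge, these are the first classically chaotic systems for which the Bohigas–Giannoni–Schmit conjecture is proved. The main technical input is a local law down to the level spacing, obtained by combining the characteristic flow method with a dispersive estimate valid far beyond the Ehrenfest time. The case of $C^\infty$ potentials remains open.

*Keywords and phrases:* Quantum chaos, universality, quantum map, local law, characteristic flow.

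## 1. Introduction

According to the Wigner–Dyson–Mehta conjecture, only the symmetry class of a large random matrix is visible in its local eigenvalue statistics. For mean-field ensembles this is now a theorem in the bulk, at the edges and at the cusps. The last case, for correlated entries, was settled by Erdős, Henheik and Riabov [9]. Bulk universality has also been proved for band matrices [8, 24], for polynomials in Wigner matrices [13], and for random regular graphs with or without a weak potential [7, 19, 20].

The physical interest of these statistics rests on a stronger prediction. Bohigas, Giannoni and Schmit (BGS) conjectured that they appear in the semiclassical spectrum of a *single* quantum system whose classical limit is chaotic [6]. Quantized Anosov maps of the torus are a standard test case. The linear ones [14] are exceptional for arithmetic reasons, so the conjecture can only hold generically. It is supported by numerical experiments on nonlinear perturbations [2, 16] and by a heuristic theory of periodic orbits [18, 21]. Mathematically it is open (see the introduction of [7]), and we know of no fixed classical system for which Wigner–Dyson statistics have been proved. Semiclassical analysis describes the dynamics up to the Ehrenfest time, of order $\log(1/\hbar)$. Individual levels are resolved only at the Heisenberg time, which is a power of $1/\hbar$.

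Our main result, Theorem 2.4, proves the conjecture for generic kicked maps of finite smoothness. The potential is chosen once and does not depend on $\hbar$. A Gaussian measure is used only to give a meaning to "almost every potential". The convergence holds along the full sequence of Planck constants and in every mesoscopic arc of the spectrum. Almost every $C^1$ potential is covered in every dimension, which includes generalized standard maps of $\mathbb T^2$. Almost every $C^2$ potential is covered for $d\ge33$, which includes open families of Anosov maps.

The usual three-step strategy [11] needs a Gaussian component acting on all matrix entries, which is the role of the *fullness* assumption in [9]. Here the potential enters an $N\times N$ unitary matrix only through $N$ diagonal phases, so there is no such component. Our proof has four parts.

1. We show that a position eigenstate stays spread out for a time that is a power of $1/\hbar$. The quantum amplitudes have one-sided Fourier support as functions of the local values of the potential. Their Fourier transform therefore records which cells a path has visited, and a path visits few cells. This argument was inspired by Zhandry's recording technique [25].
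2. We use the Fourier modes of $V$ at the scale of the wavelength to drive a *characteristic flow*, as in the zig step of [9]; see also [1, 23]. This gives the local law. The matrix of squared resolvent entries has been central in the study of band matrices [10, 24], and the $\ell^4$ norm of the resolvent in that of the Anderson model [5]. We close a system of estimates for these two objects by a matrix martingale inequality.
3. Along the same flow, we show that nearby eigenvectors have Gaussian fourth moments.
4. Hence a diagonal perturbation acts on a narrow spectral window as a GOE matrix, and the theorem of Landon, Sosoe and Yau [17] applies. Gaussian concentration then removes the average over the potential.

We state the limits of the result plainly. The mechanism is diffraction by the high Fourier modes of a finitely smooth potential, and hyperbolicity is not used. For $s>1+d/2$ these modes are too weak to mix neighboring levels, so the method cannot reach $C^\infty$ potentials. We have not optimized the condition $d>16s(s-1)$.

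### Notations and conventions

Let $\Lambda=\{0,\dots,L-1\}^d$, identified with $(\mathbb Z/L\mathbb Z)^d$. Put $N=L^d$ and $\ell=\log N$. Vectors in $\mathbb C^\Lambda$ are identified with diagonal matrices. We write $\mathbf e_x$ for the standard basis, $\mathbf 1$ for the all-ones vector, and $\Pi=N^{-1}\mathbf 1\mathbf 1^T$. The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_{\rm HS}$ is the unnormalized Hilbert–Schmidt norm. Entrywise conjugation and entrywise product are denoted by $\bar X$ and $X\circ Y$. Constants $c,C>0$ do not depend on $L$, and $X\sim Y$ means $cY\le X\le CY$.

An event holds *with very high probability* (w.v.h.p.) if its probability exceeds $1-N^{-D}$ for every $D$ and all large $N$. We write $X\prec Y$ if, for every $\nu>0$, the bound $|X|\le N^\nu Y$ holds w.v.h.p., simultaneously for all parameters in the stated range. Bounds for fixed spectral parameters and times extend to all of them by a union bound over a polynomially fine grid and Hölder continuity. We use this without further comment.

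## 2. Main results

### 2.1. Assumptions

For an even integer $a$ and $V\in C^1(\mathbb T^d)$, consider the kicked map
$$\Phi(q,p)=\big(p,\ ap-q+\nabla V(p)\big),\qquad (q,p)\in\mathbb T^{2d}. \tag{2.1}$$
For $a=2$ this is the standard map with potential $V$. Suppose that $V\in C^2$ and $a>2+\sup\|\nabla^2V\|$. Then $D\Phi$ strictly preserves and expands the cone $|\delta p|\ge|\delta q|$, and its inverse does the same to the complementary cone. In this case $\Phi$ is an Anosov diffeomorphism, known as a perturbed cat map.

The quantization of $\Phi$ with $2\pi\hbar=1/L$ is the unitary matrix
$$U=e^{i\Theta/2}\mathcal Fe^{i\Theta/2},\qquad \mathcal F_{xy}=\frac{e^{-2\pi i\,x\cdot y/L}}{\sqrt N},\qquad \Theta_x=2\pi\Big(\frac{a|x|^2}{2L}+LV(x/L)\Big). \tag{2.2}$$
To see the correspondence, let $\hat q=x/L$ and $g(\hat p)=\mathcal F^*g(\hat q)\mathcal F$. The matrix $U$ is conjugate to $U'=e^{i\Theta}\mathcal F$, and for fixed $k\in\mathbb Z^d$ we have, in norm,
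$$U'^*e^{2\pi ik\cdot\hat q}U'=e^{2\pi ik\cdot\hat p},\qquad U'^*e^{2\pi ik\cdot\hat p}U'=e^{2\pi ik\cdot(a\hat p+\nabla V(\hat p))}e^{-2\pi ik\cdot\hat q}+o(1).$$

The matrix $U$ is symmetric, which expresses time-reversal invariance. It therefore has a real orthonormal eigenbasis $u_j$. We denote its eigenvalues by $e^{i\theta_j}$.

**Assumption 2.1** (Generic potential). Let $r>1$ and $d>16r(r-1)$. The potential is $V=V_0+f$, where $V_0\in C^1(\mathbb T^d)$ is arbitrary and
$$f(q)=\sum_{k\in\mathbb Z^d}(1+|k|)^{-r-d/2}\big(\chi_k\cos2\pi k\cdot q+\chi_k'\sin2\pi k\cdot q\big).$$
Here $\chi_k,\chi'_k$ are independent standard Gaussians, which do not depend on $L$.

Almost surely $f\in C^s$ for all $s<r$.

### 2.2. Local law

For $|z|<1$ we always write $\eta=1-|z|^2$, and we set
$$Q(z)=\sum_{m\ge1}z^mU^m=\frac{zU}{1-zU},\qquad A(z)=1+Q+\bar Q=\frac{\eta}{|1-zU|^2}. \tag{2.3}$$
The matrix $A$ is real and positive. Its entry $A_{xx}$ is the Poisson integral of the measure $\rho_x=\sum_ju_j(x)^2\delta_{\theta_j}$.

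**Theorem 2.2** (Local law). *Under Assumption 2.1 there is $\varepsilon>0$ such that, for every $\varepsilon'>0$,*
$$\max_{x,y}|Q(z)_{xy}|\prec\Psi_\eta:=N^{-\varepsilon}+(N\eta)^{-1/2},\qquad \eta\ge N^{-1+\varepsilon'}.$$

### 2.3. Delocalization and universality

**Corollary 2.3** (Delocalization and local Weyl law). *We have $\max_{j,x}u_j(x)^2\prec N^{-1}$. For all $x$ and all arcs $I$ with $|I|\ge N^{-1+\varepsilon'}$,*
$$\Big|\rho_x(I)-\frac{|I|}{2\pi}\Big|\prec|I|\big(N^{-\varepsilon}+(N|I|)^{-1/3}\big). \tag{2.4}$$

Let $\mathrm{Sine}_1$ denote the bulk limit of the GOE, normalized to unit intensity. For $\omega\in\mathbb R/2\pi\mathbb Z$ let
$$\mathcal X_L^\omega=\sum_j\delta_{N(\theta_j-\omega)/2\pi},\qquad \theta_j-\omega\in(-\pi,\pi].$$

**Theorem 2.4** (Universality for a fixed map). *Under Assumption 2.1, almost every $V$ has the following property. Let $\varepsilon'>0$, let $I_L$ be any arcs with $|I_L|\ge N^{-1+\varepsilon'}$, and let $\omega$ be uniformly distributed in $I_L$. Then $\mathcal X_L^\omega$ converges in law to $\mathrm{Sine}_1$ as $L\to\infty$.*

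*In particular, the empirical distribution of the spacings $N(\theta_{j+1}-\theta_j)/2\pi$ converges to the GOE spacing distribution.*

In this statement $V$ is fixed, and the only randomness is the choice of $\omega$.

A Borel subset of a Banach space is *prevalent* if some tight probability measure gives full mass to all of its translates [15]. This is the standard meaning of "almost every" in infinite dimensions, and prevalent sets are dense.

**Corollary 2.5** (BGS conjecture). *Let $s\ge1$ and $d>16s(s-1)$. The conclusion of Theorem 2.4 holds for a prevalent set of $V\in C^s(\mathbb T^d)$ and all even $a$. In particular, if $d\ge33$ and $a\ge4$, it holds for almost all of the Anosov maps (2.1) with $\sup\|\nabla^2V\|<a-2$.*

## 3. Strategy: Proof of the main results

### 3.1. Two scales of the potential

For a small constant $c_0>0$, put
$$\Gamma=c_0L^{2-2r},\qquad K=\lfloor L^{1/r}N^{-\varepsilon}\rfloor,\qquad \eta_*=\Gamma^2N^{-2\varepsilon}.$$
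Since $d>16r(r-1)$, we can fix $0<\varepsilon<1/100$ so small that, for large $L$,
$$K^{-d/2}\le\Gamma^4N^{-8\varepsilon}. \tag{3.1}$$
In particular $\Gamma\ge N^{-1/8}$ and $\eta_*\ge N^{-1/2}$.

Take $0\le b\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one. For $\alpha\in(\mathbb Z/K\mathbb Z)^d$ let $b_\alpha(x)=b(Kx/L-\alpha)$, extended periodically. For each $x$, the vector $\mathbf b(x)=(b_\alpha(x))_\alpha$ is a probability vector with at most $2^d$ nonzero entries.

**Lemma 3.1** (Decomposition). *If $c_0$ is small enough, then $\Theta$ has the same law as $\Theta_\Gamma$, where*
$$\Theta_t=\Theta'+\sum_\alpha\gamma_\alpha b_\alpha+B_t,\qquad 0\le t\le\Gamma.$$
*The three summands are independent, $B$ is a standard Brownian motion in $\mathbb R^\Lambda$, and the $\gamma_\alpha$ are i.i.d. centered Gaussians with standard deviation $\tau\ge N^\varepsilon$.*

*Proof.* For $g\in\mathbb R^\Lambda$ let $\mu_g=\sum_xg_x\delta_{x/L}$. The variance of $\int f\,d\mu_g$ equals
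$$\sum_k(1+|k|)^{-2r-d}|\hat\mu_g(k)|^2=\|\mu_g\|^2_{H^{-r-d/2}}.$$
Keeping only $k\in\Lambda$ and using Parseval's identity, we bound it from below by $cL^{-2r}\|g\|^2$.

The bumps have bounded overlap, so $\|\sum_\alpha v_\alpha b(K\cdot-\alpha)\|_{H^j}\le CK^{j-d/2}\|v\|$ for each integer $j\ge0$. By interpolation this also holds for $j=r+d/2$. By duality, the variance is therefore at least $cK^{-2r}\sum_\alpha\langle b_\alpha,g\rangle^2$.

Averaging the two lower bounds shows that the covariance of $\Theta$ dominates $\Gamma+\tau^2\sum_\alpha b_\alpha b_\alpha^T$, with $\tau=cLK^{-r}\ge N^\varepsilon$. Let $\Theta'$ be Gaussian, with the mean of $\Theta$ and the remaining covariance. ∎

We define $U_t,Q_t,A_t$ by (2.2) and (2.3), with $\Theta_t$ in place of $\Theta$. Let $\mathscr G_t$ be the $\sigma$-algebra generated by $\Theta'$, $\gamma$ and $(B_{t'})_{t'\le t}$.

### 3.2. The four steps

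**Proposition 3.2** (Dispersion). *For $t\in[0,\Gamma]$ and $|z|<1$,*
$$\max_{x,y}|Q_t(z)_{xy}|\prec\eta^{-3/2}K^{-d/2}.$$
*By (3.1), the right side is at most $\Gamma N^{-5\varepsilon}$ when $\eta\ge\eta_*$.*

**Proposition 3.3** (Local law along the flow). *For $t\in[\Gamma/2,\Gamma]$ and $\eta\ge N^{-1+\varepsilon'}$,*
$$\max_{x,y}|Q_t(z)_{xy}|\prec\Psi_\eta. \tag{3.2}$$
*If moreover $\eta\le\eta_*$, then simultaneously for all $g\in\mathbb C^\Lambda$ with $g\perp\mathbf 1$,*
$$\operatorname{Tr}\big[A_t(z)\,g\,A_t(z)\,\bar g\big]\prec\eta^{-1}\Psi_\eta\|g\|^2. \tag{3.3}$$

*Proof of Theorem 2.2 and Corollary 2.3.* The theorem is (3.2) at $t=\Gamma$. We prove the corollary for every $U_t$ with $t\in[\Gamma/2,\Gamma]$.

By (3.2), the Poisson integral of $\rho_x$ is $1+\mathcal O_\prec(\Psi_\eta)$. Hence $\rho_x(I)\le C|I|$ w.v.h.p. for all arcs with $|I|\ge N^{-1+\varepsilon'/3}$. As $\varepsilon'$ is arbitrary, this gives delocalization.

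Now integrate the Poisson integral over $I$, with $\eta=|I|^{2/3}N^{-1/3}$. The Poisson smoothing of $1_I$ differs from $1_I$ by at most $C\eta/(\eta+\operatorname{dist}(\cdot,\partial I))$. The integral of this function against $\rho_x$ is at most $C\eta\ell$. The total error is thus $\prec\eta+|I|\Psi_\eta$, which is (2.4). ∎

Fix $0<\varepsilon_1\le\varepsilon/4$ and introduce the scales
$$n_1=N^{\varepsilon_1},\quad n_2=n_1^{1/20},\quad n_3=n_2^{1/10},\quad n_4=n_3^{1/2},\qquad \sigma=n_4/N,\quad t_1=\Gamma-\sigma.$$
Write $I(\omega,n)=[\omega-n/N,\omega+n/N]$. Define the symmetric tensor
$$\kappa_{xyvw}=N\,1_{x=y=v=w}-\delta_{xy}\delta_{vw}-\delta_{xv}\delta_{yw}-\delta_{xw}\delta_{yv}. \tag{3.4}$$
For an arc $I$, let $\mathfrak K(I)$ be the sum of $\langle\kappa,u_i\otimes u_j\otimes u_k\otimes u_l\rangle^2$ over all quadruples of eigenvectors of $U_{t_1}$ with eigenphases in $I$. It measures how far the fourth moments of these eigenvectors are from the Gaussian ones.

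**Proposition 3.4** (Fourth moments). *For each $\omega$, we have $\mathfrak K(I(\omega,2n_1))\le Cn_1^{3/4}$ w.v.h.p.*

For $0\le O\in C_c^\infty(\mathbb R)$ put $\mathcal L^\omega=\exp(-\int O\,d\mathcal X_L^\omega)$, computed for $U_\Gamma$. Let $\mathcal L_*$ be the expectation of the same functional under $\mathrm{Sine}_1$.

**Proposition 3.5** (Relaxation). *There is an event in $\mathscr G_{t_1}$, of very high probability, on which the following holds. For almost every $\omega$ with $\mathfrak K(I(\omega,n_2))\le n_1^{-1/8}$,*
$$\big|\mathbb E[\mathcal L^\omega\mid\mathscr G_{t_1}]-\mathcal L_*\big|\le o(1),$$
*where the bound is deterministic and independent of $\omega$.*

### 3.3. Proofs of Theorem 2.4 and Corollary 2.5

Fix $\omega_0$ and $O$. Let $X$ be the average of $\mathcal L^\omega$ over $\omega\in I(\omega_0,n_1)$.

*The conditional mean.* A quadruple of eigenphases lies in $I(\omega,n_2)$ only for a set of $\omega$ of measure at most $2n_2/N$. By Proposition 3.4, the average of $\mathfrak K(I(\omega,n_2))$ over $I(\omega_0,n_1)$ is therefore at most $Cn_2n_1^{-1/4}$. So the hypothesis of Proposition 3.5 holds for all but a fraction $Cn_2n_1^{-1/8}=o(1)$ of these $\omega$. It follows that, w.v.h.p.,
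$$\mathbb E[X\mid\mathscr G_{t_1}]=\mathcal L_*+o(1). \tag{3.5}$$

*Concentration.* Given $\mathscr G_{t_1}$, the variable $X$ is a smooth function of the Gaussian vector $\xi=B_\Gamma-B_{t_1}$. First order perturbation theory gives
$$\partial_{\xi_x}X=\sum_jc_ju_j(x)^2,\qquad c_j=\partial X/\partial\theta_j.$$
Because of the average over $\omega$, we have $|c_j|\le CN/n_1$. Only the eigenphases in $I(\omega_0,2n_1)$ contribute, and w.v.h.p. there are at most $Cn_1$ of them. Moreover $|\sum_jc_j|=|\partial_{\omega_0}X|\le N/n_1$, so $\|\Pi\nabla X\|\le\sqrt N/n_1$.

Take $z=|z|e^{-i\omega_0}$ with $\eta=n_1/N$. Then $A_\Gamma(z)\ge c/\eta$ on the contributing eigenvectors. For a real unit vector $g\perp\mathbf 1$, the Cauchy–Schwarz inequality and (3.3) give
$$\langle g,\nabla X\rangle^2\le C\frac{N^2}{n_1}\,\eta^2\operatorname{Tr}[A_\Gamma gA_\Gamma g]\prec Nn_1^{-1/2}.$$
Thus $\sigma\|\nabla X\|^2\prec n_4n_1^{-1/2}\le n_1^{-1/4}$, while $\|\nabla X\|\le N^C$ always. The Gaussian Poincaré inequality in $L^p$ states that
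$$\big\|X-\mathbb E[X\mid\mathscr G_{t_1}]\big\|_{L^p}\le C_p\sqrt\sigma\,\big\|\,\|\nabla X\|\,\big\|_{L^p}.$$
Since $p$ is arbitrary, $X-\mathbb E[X\mid\mathscr G_{t_1}]\prec n_1^{-1/8}$.

*Conclusion.* Together with (3.5), this shows that $X=\mathcal L_*+o(1)$ w.v.h.p., simultaneously for all $\omega_0\in2\pi N^{-1}\mathbb Z$. This is a statement about the law of $U$, so by Lemma 3.1 it holds for the original matrix (2.2). By the Borel–Cantelli lemma, it holds almost surely for all large $L$, all rational $\varepsilon_1\le\varepsilon/4$, and all $O$ in a countable convergence-determining family.

Choose $\varepsilon_1<\varepsilon'$. Up to a fraction $o(1)$ of its length, $I_L$ is a disjoint union of arcs $I(\omega_0,n_1)$. Hence the Laplace functionals converge, which proves convergence in law.

For the spacings $s_j=N(\theta_{j+1}-\theta_j)/2\pi$, take $I_L$ to be the whole circle. The probability that $\mathcal X_L^\omega$ has no point in $[0,x]$ equals $N^{-1}\sum_j(s_j-x)_+$. These convex functions converge to the gap probability of $\mathrm{Sine}_1$, which is smooth. So their derivatives converge as well. This proves Theorem 2.4.

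For Corollary 2.5, choose $r>s$ with $d>16r(r-1)$ and use the law of $f$ in the definition of prevalence. ∎

## 4. Dispersion: Proof of Proposition 3.2

Fix $t$ and condition on $\Theta'$ and $B_t$, so that only $\gamma$ is random. We show that
$$|(U_t^m)_{xy}|\prec(m/K^d)^{1/2},\qquad m\ge1. \tag{4.1}$$
The proposition follows by multiplying with $|z|^m$ and summing. The cases $m=1$ and $m\ge K^d$ are trivial. For the other $m$,
$$|(U_t^m)_{xy}|=|\mathcal Z|,\qquad \mathcal Z=\sum_w\mathcal F_{xw}\psi(w),\qquad \psi=(e^{i\Theta_t}\mathcal F)^{m-1}\mathbf e_y.$$
As a function of $\gamma$, the entry $\psi(w)$ is a finite linear combination of the exponentials
$$\exp\big(i\gamma\cdot[\mathbf b(w_1)+\dots+\mathbf b(w_{m-1})]\big),\qquad w_{m-1}=w. \tag{4.2}$$

Put $\delta=2^{-d-2}$. Let $\mathcal H_k\subset L^2(\mathbb R^{K^d},d\gamma)$ be the space of functions whose Fourier transform is supported in
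$$\Omega_k=\{v'+v'':\ \|v'\|_\infty\le\delta,\ \ v''\ge0,\ \ \|v''\|_1\le k\}.$$
We claim that for $\Xi\in\mathcal H_k$,
$$\mathcal Z\Xi\in\mathcal H_{k+m},\qquad \|\mathcal Z\Xi\|_{L^2}^2\le C(k+m)K^{-d}\|\Xi\|_{L^2}^2. \tag{4.3}$$

For each $w$ choose $\alpha(w)$ with $b_{\alpha(w)}(w)\ge2^{-d}=4\delta$. Multiplication by (4.2) translates the Fourier transform by a *nonnegative* vector of total mass $m-1$, whose coordinate $\alpha(w)$ is at least $4\delta$. So the Fourier transform of $\psi(w)\Xi$ is supported in
$$\Omega_{k+m}\cap\{v:v_{\alpha(w)}\ge3\delta\}.$$
A point $v\in\Omega_{k+m}$ has at most $(k+m)/2\delta$ coordinates of size $3\delta$ or more. Each $\alpha$ equals $\alpha(w)$ for at most $CN/K^d$ sites $w$. Hence at most $C(k+m)N/K^d$ sites contribute at any given $v$. Since $|\mathcal F_{xw}|^2=1/N$, the Cauchy–Schwarz inequality gives
$$|\widehat{\mathcal Z\Xi}(v)|^2\le C(k+m)K^{-d}\sum_w|\widehat{\psi(w)\Xi}(v)|^2.$$
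Integrating over $v$ and using $\sum_w|\psi(w)|^2=1$ proves (4.3).

Let $\varphi$ be the square root of the density of $\gamma$. Then $|\hat\varphi|^2$ is a Gaussian density with variance $1/4\tau^2\le N^{-2\varepsilon}$ in each coordinate. So $\varphi$ is within $N^{-D}$ of its orthogonal projection onto $\mathcal H_0$, for every $D$. Apply (4.3) $p$ times to this projection, and use $|\mathcal Z|\le1$ for the remainder. We obtain
$$\big(\mathbb E|\mathcal Z|^{2p}\big)^{1/2}=\|\mathcal Z^p\varphi\|_{L^2}\le(CpmK^{-d})^{p/2}+N^{-D}.$$
Markov's inequality yields (4.1). ∎

## 5. Characteristic flow: Proof of Proposition 3.3

For $\eta\ge\eta_*$, the bound (3.2) is contained in Proposition 3.2. So fix a terminal time $T\in[\Gamma/2,\Gamma]$ and a point $z$ with $N^{-1+\varepsilon'}\le1-|z|^2\le\eta_*$. Let $\Psi_*$ be the value of $\Psi_\eta$ at this point.

### 5.1. The flow

The characteristic is $z_t=e^{(t-T)/2}z$. Along it we put
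$$\zeta=z_te^{i\Theta_t},\qquad R=(\bar{\mathcal F}-\zeta)^{-1},\qquad \eta=1-|z_t|^2.$$
At $t=0$ the value of $\eta$ is $\eta_0\sim\Gamma$. The matrix $R$ is symmetric, and $Q_t(z_t)=\zeta^{1/2}R\zeta^{1/2}$. Hence
$$\|R\|\le2/\eta,\qquad \|R^{-1}\|\le2,\qquad \eta\|R\mathbf e_x\|^2=1+2\operatorname{Re}(\zeta_xR_{xx}). \tag{5.1}$$
The last relation is the Ward identity.

The characteristic is chosen so that $d\zeta=i\zeta\,dB$. We pass to the time $u=\log(\eta_0/\eta)\le\ell$, for which $du=|z_t|^2dt/\eta$. Write $\hat\zeta=\zeta/|z_t|$ and $\mathsf d=(R_{xx})_x$. Itô's formula gives, with a standard Brownian motion $\beta$,
$$dR=R\,dZ\,R,\qquad dZ=i\sqrt\eta\,\hat\zeta\,d\beta-\eta\,\hat\zeta^2\mathsf d\,du. \tag{5.2}$$
The matrices $P=\eta\,\bar R\circ R$ and $\tilde P=\eta\,R\circ R$ therefore satisfy
$$\begin{aligned}dP&=(-P+P^2)\,du+2\eta\operatorname{Re}\big[\bar R\circ(R\,dZ\,R)\big],\\ d\tilde P&=(-\tilde P-\tilde P\hat\zeta^2\tilde P)\,du+2\eta\,R\circ(R\,dZ\,R).\end{aligned} \tag{5.3}$$
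Let $P^\perp=(1-\Pi)P(1-\Pi)$ and $\mu=\max_{x,y}|R_{xy}|$. By (5.1), the row sums of $P$ are $1+\mathcal O(\mu)$. So
$$\|P-\Pi-P^\perp\|\le C\mu. \tag{5.4}$$

**Lemma 5.1** (Riccati estimate). *Let $\psi\le N^{-c}$ be deterministic, and suppose that $\mu\le\psi$ from time $u_0$ up to a stopping time. Let $X$ be $P^\perp$ or $\tilde P$, and suppose that $\|X(u_0)\|\le1-g_0$ with $g_0\ge4\ell^2\psi$. Then w.v.h.p., up to the stopping time,*
$$\|X(u)\|\le C\ell^2\psi+Cg_0^{-1}e^{-(u-u_0)}\|X(u_0)\|.$$

*Proof.* Consider the last term in either line of (5.3). Its drift is a symmetric matrix whose absolute row sums are at most
$$2\eta^2\max_x\|R\mathbf e_x\|\,\|R\hat\zeta^2\mathsf dR\mathbf e_x\|\le C\psi.$$
By the Schur test, its norm is at most $C\psi$.

Its martingale part has the form $\sum_wN_w\,d\beta_w$ with symmetric $N_w$. Let $R^\#=\bar R$ in the first line and $R^\#=R$ in the second. For any vector $g$, which may be taken real in the first case,
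$$\sum_w\|N_wg\|^2\le4\eta^3\sum_{x,w}|R_{xw}|^2|(R^\#gR)_{xw}|^2\le4\eta^3\psi^2\|R\|^2\|gR\|_{\rm HS}^2\le C\psi^2\|g\|^2.$$
By Lemma A.1(ii), the martingale part $\mathcal N$ of $X$, started at $u_0$, satisfies $\|\mathcal N\|\le\ell^{3/2}\psi$ w.v.h.p.

By (5.4), $(P^2)^\perp=(P^\perp)^2+\mathcal O(\psi)$. Also $\|X\|\le C$ by the Schur test. So in both cases the upper right derivative of $y=\|X-\mathcal N\|$ satisfies
$$y'\le-y+y^2+\ell^2\psi.$$
The right side has roots $y_-\le2\ell^2\psi$ and $y_+\ge1-2\ell^2\psi$. For the corresponding differential equation, the ratio $(y-y_-)/(y_+-y)$ decays at the rate $y_+-y_-$. Since $\ell^3\psi\le1$, the claim follows by comparison. ∎

### 5.2. Opening the gap

Let $u_*$ be the time at which $\eta=\eta_*$. By Proposition 3.2, w.v.h.p. $\mu\le\psi:=\Gamma N^{-4\varepsilon}$ on $[0,u_*]$. We claim that at $u=0$,
$$\|P^\perp\|,\ \|\tilde P\|\le1-c\Gamma. \tag{5.5}$$

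Let $g,h$ be unit vectors. For $P^\perp$, take $g,h\perp\mathbf 1$ and $R'=R$. For $\tilde P$, take $R'=\bar R$. By (5.1),
$$2\eta\operatorname{Re}\sum_{x,y}g_xR_{xy}\overline{R'_{xy}h_y}=2+\mathcal O(\psi)-\eta\|gR-R'h\|_{\rm HS}^2. \tag{5.6}$$
Multiplying by the inverses of $R'$ and $R$ gives
$$\|gR-R'h\|_{\rm HS}\ge\tfrac14\|R'^{-1}g-hR^{-1}\|_{\rm HS}.$$
Off the diagonal, the last matrix has entries $\bar{\mathcal F}_{xy}(g_y-h_x)$ in the first case, and $\mathcal F_{xy}g_y-\bar{\mathcal F}_{xy}h_x$ in the second.

Sum the squared moduli of these expressions over all $x,y$. In the first case the cross term vanishes, because $g\perp\mathbf 1$. In the second it is $\mathcal O(N^{-1/2})$, because $\|\mathcal F\circ\mathcal F\|\le2^{d/2}N^{-1/2}$. The terms with $x=y$ contribute at most $4/N$. So the off-diagonal sum is at least $1$, and (5.6) is at most $2+C\psi-\eta_0/16$. This proves (5.5).

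Now apply Lemma 5.1 with $g_0=c\Gamma$. Since $e^{-u_*}\le C\Gamma N^{-2\varepsilon}$, we find that w.v.h.p.
$$\mu+\|P-\Pi\|+\|\tilde P\|\le CN^{-2\varepsilon}\qquad\text{at }u=u_*. \tag{5.7}$$

### 5.3. Down to the level spacing

Fix $\nu>0$ so small that $N^{3\nu}\Psi_*\le1$. Run the flow from $u_*$, and stop it if $\mu$ reaches $\psi:=N^\nu\Psi_*$. All estimates below hold up to this stopping time. By Lemma 5.1, (5.4) and (5.7),
$$\|P-\Pi\|+\|\tilde P\|\prec\psi. \tag{5.8}$$

*The $\ell^4$ norm.* Put
$$Y=\eta^{-1}\max_x\|P\mathbf e_x\|^2=\eta\max_x\|R\mathbf e_x\|_4^4.$$
By (5.1), $Y\le C\mu^2\le C\psi^2$. We improve this bound. Integrating (5.2),
$$R(u)=R(u_*)+\mathcal M(u)-\int_{u_*}^u\eta\,R\hat\zeta^2\mathsf dR\,du',\qquad d\langle\mathcal M_{xy}\rangle=\eta^{-1}(P^2)_{xy}\,du. \tag{5.9}$$
Here $\langle\cdot\rangle$ is the sum of the quadratic variations of the real and imaginary parts.

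Each column of the integrand has $\ell^2$ norm at most $C\psi\eta^{-1/2}$ and $\ell^\infty$ norm at most $C\psi$. Its $\ell^4$ norm is thus at most $C\psi\eta^{-1/4}$. For the martingale, (5.8) gives
$$\|P^2\mathbf e_x\|\le\|\Pi P\mathbf e_x\|+\|P-\Pi\|\,\|P\mathbf e_x\|\prec N^{-1/2}+\psi^2\eta^{1/2}.$$
Applying Lemma A.1(i) to each entry and then Minkowski's inequality, we get
$$\|\mathcal M(u)\mathbf e_x\|_4^2\prec N^{-9}+\int_{u_*}^u\eta^{-1}\|P^2\mathbf e_x\|\,du'\prec\eta^{-1}N^{-1/2}+\psi^2\eta^{-1/2}.$$
Insert these bounds and (5.7) into (5.9). The result is
$$Y^{1/2}\prec N^{-2\varepsilon}+(N\eta)^{-1/2}+\psi^2\prec\Psi_*.$$

*The entries.* Since $\eta^{-1}(P^2)_{xy}\le Y$, we now have $\mathcal M_{xy}\prec\Psi_*$. The diagonal of (5.9) reads
$$\mathsf d(u)=\mathsf d(u_*)+\operatorname{diag}\mathcal M(u)-\int_{u_*}^u\tilde P\hat\zeta^2\mathsf d\,du'.$$
Iterate this identity $k$ times. In the explicit terms use $\|\tilde P\|_{\ell^\infty\to\ell^\infty}\le2$, which follows from (5.1). In the remainder use (5.8) and $\|\mathsf d\|\le\sqrt N$. This gives
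$$\|\mathsf d\|_\infty\prec\Psi_*+\psi^k\sqrt N,$$
and the last term is negligible for a large fixed $k$. The entries of the integrand in (5.9) are bounded by $C\|\mathsf d\|_\infty$, so $\mu\prec\Psi_*$.

Hence w.v.h.p. the flow is never stopped. This proves (3.2). Since $\nu$ is arbitrary, (5.8) holds with $\Psi_*$ in place of $\psi$.

Finally, $\operatorname{Tr}[AgA\bar g]=\langle g,(A\circ A)g\rangle$, and
$$A\circ A=\operatorname{diag}(1+4\operatorname{Re}Q_{xx})+2\eta^{-1}\big(|z|^2P+\operatorname{Re}(\zeta\tilde P\zeta)\big).$$
Since $\Pi g=0$ and $\eta\le\Psi_*$, the bound (3.3) follows. ∎

## 6. Fourth moments of eigenvectors: Proof of Proposition 3.4

Let $z_t$ be the characteristic with argument $-\omega$ that has $\eta=n_1/N$ at time $t_1$. Write $n=N\eta$ along it. We start at the time $t_0\ge\Gamma/2$ at which $n=n_1^4\le N^\varepsilon$. We stop the flow if one of the bounds in Proposition 3.3 fails by a factor $N^\nu$, where $\nu$ is arbitrarily small. W.v.h.p. this does not happen.

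For $0\le k\le\log_2N$, the curves $z^k_t=e^{-2^k/N}z_t$ are also characteristics, with heights $\eta_k\sim\eta+2^k/N$. Let
$$A_k=A_t(z_t^k),\qquad F_k=1+2Q_t(z_t^k),\qquad \mathbf A=\sum_kA_k.$$
Let $\mathscr F$ be the family of all $F_k$ and $\bar F_k$. These matrices are functions of $U_t$. Comparing eigenvalues and using (3.2), we get
$$c|1-z_tU_t|^{-1}\le\mathbf A\le C\ell/\eta,\qquad \mathbf A_{xx}\le C\ell,\qquad |F|\le C\mathbf A,\qquad \|F\|\le C/\eta \tag{6.1}$$
for all $F\in\mathscr F$. We write $\|X\|_{\mathbf A}=\|\mathbf A^{1/2}X\mathbf A^{1/2}\|_{\rm HS}$.

### 6.1. Two a priori bounds

**Lemma 6.1.** *For all $g\perp\mathbf 1$ we have $\|g\|_{\mathbf A}^2\prec\eta^{-1}n^{-1/2}\|g\|^2$. For all matrices $X$ and all $F,F'\in\mathscr F$,*
$$\sum_w|(FXF')_{ww}|^2\prec\frac{n^{-1/2}}{\eta}\|X\|_{\mathbf A}^2+\frac1N|\operatorname{Tr}FXF'|^2. \tag{6.2}$$

*Proof.* We bound $\operatorname{Tr}[A_kgA_l\bar g]$ for $k\le l$. If $\eta_l\le\eta_*$, use Harnack's inequality $A_k\le C(\eta_l/\eta_k)A_l$ and (3.3). This gives $\prec\eta_k^{-1}\Psi_{\eta_l}\|g\|^2\le C\eta^{-1}n^{-1/2}\|g\|^2$. If $\eta_l>\eta_*$, the trace is at most $\|A_l\|\sum_x|g_x|^2(A_k)_{xx}\le CN^{1/2}\|g\|^2$, which is smaller. This proves the first claim.

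For (6.2), split the diagonal of $FXF'$ into its mean and its part orthogonal to $\mathbf 1$. The mean gives the last term. For the other part, test against $g\perp\mathbf 1$. Since $\|F\mathbf A^{-1}\|\le C$, we have $|\operatorname{Tr}gFXF'|\le C\|g\|_{\mathbf A}\|X\|_{\mathbf A}$. ∎

**Lemma 6.2.** *Let $F,F'\in\mathscr F$ and $M=F'F$. The matrix $\kappa[M]_{vw}=\sum_{x,y}M_{xy}\kappa_{xyvw}$ satisfies*
$$N^{-5}\|\kappa[M]\|_{\mathbf A}^2\prec\eta^{-1}n^{-7/2}.$$

*Proof.* Since $M$ is symmetric, (3.4) gives $\kappa[M]=Ng-2M$, where $g_x=M_{xx}-N^{-1}\operatorname{Tr}M$. We use the identities
$$Q(z)Q(z')=z'\frac{Q(z)-Q(z')}{z-z'}-Q(z'),\qquad Q(z)\overline{Q(z')}=\frac{z\bar z'}{1-z\bar z'}\big(1+Q(z)+\overline{Q(z')}\big),$$
with the difference quotient read as a derivative when $z=z'$. Together with (3.2) and Cauchy's estimate for $\partial_zQ$, they show that $M_{xx}$ is a constant up to an error $\prec\eta^{-1}n^{-1/2}$. Hence $\|g\|^2\prec N\eta^{-2}n^{-1}$. By Lemma 6.1 and (6.1),
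$$\|Ng\|_{\mathbf A}^2\prec N^3\eta^{-3}n^{-3/2},\qquad \|M\|_{\mathbf A}^2\le C\eta^{-4}\operatorname{Tr}\mathbf A^2\prec N\eta^{-5}.$$
The claim follows from $\eta=n/N$. ∎

### 6.2. The evolution

We follow the nonnegative quantity
$$q=N^{-4}\langle\kappa,\mathbf A^{\otimes4}\kappa\rangle.$$
Apply the triangle inequality to the four terms of (3.4). By (6.1), at the initial time,
$$q(t_0)\le CN^{-2}\sum_{x,y}\mathbf A_{xy}^4+CN^{-4}(\operatorname{Tr}\mathbf A^2)^2\prec n_1^{-4}. \tag{6.3}$$

Consider any characteristic, and put $F=1+2Q$ and $D=\operatorname{diag}Q$. Itô's formula for $Q=\zeta^{1/2}R\zeta^{1/2}$ gives
$$dQ=\tfrac i4\big(F\,dB\,F-dB\big)+\tfrac14\big(Q-FDF\big)\,dt.$$
As quadratic forms on real vectors, $\operatorname{Re}Q\le A/2$ and $\pm\operatorname{Re}(FDF)\le\|D\|F^*F\le4\|D\|A/\eta$. Summing over the characteristics $z^k_t$, we obtain
$$d\mathbf A=\sum_wS_w\,dB_w+\mathcal D\,dt,\qquad S_w=-\tfrac12\sum_k\operatorname{Im}\big(F_k\mathbf e_w\mathbf e_w^TF_k\big),$$
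where $\mathcal D\le CN^{\nu}\eta^{-1}n^{-1/2}\mathbf A$.

Let $X$ range over the $N^2$ real symmetric matrices obtained from $\kappa$ by applying $\mathbf A^{1/2}$ to its last two indices and then fixing these indices. Put $\varrho=\sum_XX\mathbf AX\ge0$. Then
$$N^4q=\sum_X\|X\|_{\mathbf A}^2=\operatorname{Tr}\varrho\mathbf A,\qquad \sum_X|\operatorname{Tr}MX|^2=\|\kappa[M]\|_{\mathbf A}^2.$$
By the symmetry of $\kappa$,
$$N^4dq=4\operatorname{Tr}[\varrho\,d\mathbf A]+6\sum_w\sum_X\operatorname{Tr}[XS_wXS_w]\,dt.$$

The contribution of $\mathcal D$ to the drift of $q$ is bounded above by $CN^\nu\eta^{-1}n^{-1/2}q$. For the Itô term we use
$$|\operatorname{Tr}[XS_wXS_w]|\le\sum_{F,F'\in\mathscr F}|(FXF')_{ww}|^2,$$
followed by (6.2) and Lemma 6.2. Its contribution is $\prec\eta^{-1}(n^{-1/2}q+n^{-7/2})$.

For the martingale part, apply (6.2) to $\varrho$. By positivity, $\|\varrho\|_{\mathbf A}\le N^4q$ and $|\operatorname{Tr}F\varrho F|\le C\eta^{-1}N^4q$. Therefore
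$$\frac{d\langle q\rangle}{dt}\prec\eta^{-1}n^{-1/2}q^2.$$

Now put $\phi=n_1^{-13/4}$, and recall that $n\ge n_1$ and $\int dt/\eta\le C\ell$. The total drift of $\log(q+\phi)$ is bounded above by a quantity $\prec n_1^{-1/4}$. Its quadratic variation is $\prec n_1^{-1/2}$. By Lemma A.1(i) and (6.3), w.v.h.p.
$$q(t_1)\le2\big(q(t_0)+\phi\big)\le4n_1^{-13/4}.$$
At time $t_1$ we have $\mathbf A\ge cN/n_1$ on the eigenvectors with eigenphases in $I(\omega,2n_1)$. Hence
$$\mathfrak K(I(\omega,2n_1))\le Cn_1^4\,q(t_1)\le Cn_1^{3/4}.\qquad∎$$

## 7. Reduction to Dyson Brownian motion: Proof of Proposition 3.5

We condition on $\mathscr G_{t_1}$. We work on the event that (2.4) holds for $U^0=U_{t_1}$ with a factor $N^\nu$, where $\varepsilon'$ and $\nu$ are sufficiently small compared with $\varepsilon_1$. Summing (2.4) over $x$ gives the corresponding estimate for the number of eigenphases in an arc.

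After multiplying $U^0$ by $e^{-i\omega}$, we may assume $\omega=0$. Excluding finitely many $\omega$, we may also assume that $-1$ is not an eigenvalue. We have $U_\Gamma=e^{i\xi/2}U^0e^{i\xi/2}$, where the $\xi_x$ are independent centered Gaussians of variance $\sigma$.

It suffices to prove that $\mathcal X^0_L$ converges in law to $\mathrm{Sine}_1$ along every sequence of matrices $U^0$ satisfying our hypotheses. We replace the matrix three times. Each replacement moves the points within $\mathcal O(1/N)$ of the origin by $o(1/N)$, with probability $1-o(1)$.

### 7.1. Cayley transform

As in [12], we pass to a Hermitian problem. Let $H^0$ be the real symmetric matrix with the eigenvectors of $U^0$ and eigenvalues $2\tan(\theta^0_j/2)$. Put $k=\tan((\xi-\theta)/2)$. Then
$$(1-ik)\big(1-e^{i(\xi-\theta)}U^0\big)\big(1-iH^0/2\big)=-i\,(H^0+2k).$$
So the small eigenphases $\theta$ of $U_\Gamma$ are the points where $H^0+2k$ is singular, counted with multiplicity.

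This matrix is strictly decreasing in $\theta$. For $|\theta|\le N^{-1/2}$, it differs from $H^0+\xi-\theta$ by at most $N^{-5/4}$ in norm, w.v.h.p. By Weyl's inequality, we may replace $U_\Gamma$ by
$$H=H^0+\xi.$$

### 7.2. Restriction to a window

Let $J$ be the span of the eigenvectors with $|\theta_j^0|\le n_2/N$, and let $J'$ be its orthogonal complement. Subscripts $J,J'$ denote blocks. We compare $H$ with $H_{JJ}$.

Put $\eta=n_3/N$ and
$$W=|H^0-i\eta|^{-1/2},\qquad \Upsilon=W^2(H^0-i\eta),\qquad X=W\xi W.$$
Then $\Upsilon$ is unitary, and
$$G:=(H-i\eta)^{-1}=W(\Upsilon+X)^{-1}W.$$
We have $\|W\|^2\le N/n_3$ and $\|W_{J'J'}\|^2\le N/n_2$. By (2.4), $(W^2)_{xx}\le C\ell$. Since
$$\sum_x(W\mathbf e_x\mathbf e_x^TW)^2\le C\ell\,W^2,$$
and likewise for the block $J'J'$, Lemma A.1(ii) gives
$$\|X\|\prec(n_4/n_3)^{1/2},\qquad \|X_{J'J'}\|\prec(n_4/n_2)^{1/2}.$$
In particular $\|(\Upsilon+X)^{-1}\|\le2$ w.v.h.p. So all blocks of $G$ other than $G_{JJ}$ have norm at most $C\eta^{-1}(n_3/n_2)^{1/2}$.

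By the Schur complement formula,
$$G_{JJ}=W_{JJ}\big(\Upsilon_{JJ}+X_{JJ}-\Sigma\big)^{-1}W_{JJ},\qquad \Sigma=(W\xi G'\xi W)_{JJ}+\mathcal O_\prec\big((n_4/n_2)^{1/2}\big),$$
where $G'$ is $(H^0-i\eta)^{-1}$ multiplied by the projection onto $J'$. We bound the mean and the fluctuation of the first term of $\Sigma$.

Its mean has norm at most $\sigma\eta^{-1}\max_x|G'_{xx}|$, and
$$G'_{xx}=\int_{|\theta|>n_2/N}\tfrac12\cot(\theta/2)\,\rho_x(d\theta)+\mathcal O(n_3/n_2).$$
The integrand is odd. By (2.4), $|\rho_x([0,\theta])-\rho_x([-\theta,0))|\le CN^\nu n_2^{-1/3}\theta$ for $\theta\ge n_2/N$. Integration by parts gives $|G'_{xx}|\le C\ell N^\nu n_2^{-1/3}$.

By Wick's formula, the expected squared Hilbert–Schmidt norm of the fluctuation is at most
$$2\sigma^2\sum_{x,y}(W^2)_{xx}(W^2)_{yy}|G'_{xy}|^2\le C\ell^2\sigma^2\frac{N^2}{n_2}=C\ell^2\frac{n_4^2}{n_2}.$$
Hence $\|\Sigma\|\le n_2^{-1/4}$ with probability $1-o(1)$. On this event,
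$$\big\|G-(H_{JJ}-i\eta)^{-1}\oplus0\big\|\le C\eta^{-1}n_2^{-1/4}.$$

Thus the unitary matrices $\frac{H+i\eta}{H-i\eta}$ and $\frac{H_{JJ}+i\eta}{H_{JJ}-i\eta}\oplus1$ are within $Cn_2^{-1/4}$ of each other. By the theorem of Bhatia and Davis [3], the eigenvalues of two unitary matrices can be matched so that the distance in each pair is at most the norm of their difference. So the eigenvalues of $H$ and $H_{JJ}$ near the origin agree up to
$$C\eta\,n_2^{-1/4}=o(1/N).$$

### 7.3. The Gaussian component

In the eigenbasis of $H^0$, the Gaussian matrix $\xi_{JJ}$ has covariance
$$\mathbb E\,\xi_{ij}\xi_{kl}=\frac\sigma N\Big(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}+\langle\kappa,u_i\otimes u_j\otimes u_k\otimes u_l\rangle\Big).$$
Without the last term, this is the covariance of
$$\xi'=\sqrt{\sigma/N}\,\big(\sqrt n\,\mathsf W+\chi\big),\qquad n=\dim J=(1+o(1))\,n_2/\pi.$$
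Here $\mathsf W$ is an $n\times n$ GOE matrix, with entries of variance $(1+\delta_{ij})/n$, and $\chi$ is an independent standard Gaussian scalar.

Let $\mathcal C,\mathcal C'$ be the two covariance operators on symmetric matrices, and put $\Delta=\mathcal C^{1/2}-\mathcal C'^{1/2}$. We have $\mathcal C'\ge2\sigma/N$ and $\mathcal C^{1/2}\Delta+\Delta\,\mathcal C'^{1/2}=\mathcal C-\mathcal C'$. Hence
$$\|\Delta\|_{\rm HS}^2\le\frac N{2\sigma}\|\mathcal C-\mathcal C'\|_{\rm HS}^2.$$
Realizing both matrices as images of one standard Gaussian vector, we obtain a coupling with
$$\mathbb E\|\xi_{JJ}-\xi'\|_{\rm HS}^2\le\frac{\sigma}{2N}\mathfrak K(I(0,n_2))\le\frac{n_4n_1^{-1/8}}{N^2}=o(N^{-2}).$$
By Weyl's inequality, we may replace $H_{JJ}$ by $H^0_{JJ}+\xi'$.

Multiplied by $N/n_2$, this matrix becomes
$$\mathsf V+\sqrt{\mathfrak t}\,\mathsf W-E,\qquad \mathsf V=\frac N{n_2}H^0_{JJ},\qquad \mathfrak t=\frac{n_4n}{n_2^2}\sim n^{-19/20},\qquad E=-\chi\frac{\sqrt{n_4}}{n_2}.$$
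By (2.4), the empirical eigenvalue distribution of $\mathsf V$ has density $\frac12+o(1)$ on $[-1,1]$, on all scales above $\mathfrak g=n^{-39/40}$. So Theorem A.2 applies with $\mathfrak G=n^{-1/4}$. We apply it conditionally on $\chi$, noting that $|E|\le\mathfrak G/2$ with probability $1-o(1)$.

It remains to identify the density in Theorem A.2. Let $m_{\mathsf V}$ be the Stieltjes transform of $\mathsf V$. By [4], $\rho_{\rm fc}(E)=v/\pi\mathfrak t$, where $v$ solves
$$v=\mathfrak t\operatorname{Im}m_{\mathsf V}(x+iv)$$
at a point $x$ with $|x-E|\le\sqrt{\mathfrak t}$. The function $v\mapsto v^{-1}\operatorname{Im}m_{\mathsf V}(x+iv)$ is decreasing, and $\operatorname{Im}m_{\mathsf V}(x+iv)=\pi/2+o(1)$ for $v\in[\mathfrak t,2\mathfrak t]$. Hence $\rho_{\rm fc}(E)=\frac12+o(1)$.

The unfolding factor in the original units is therefore
$$n\rho_{\rm fc}(E)\,\frac N{n_2}=(1+o(1))\frac N{2\pi}.$$
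So the correlation functions of the eigenvalues of $H^0_{JJ}+\xi'$, rescaled by $N/2\pi$, converge to those of $\mathrm{Sine}_1$. Since $\mathrm{Sine}_1$ is determined by its correlation functions, this implies convergence in law. ∎

## Appendix A. Technical lemmas

**Lemma A.1** (Martingale bounds).

*(i) Let $M$ be a continuous complex martingale with $M_0=0$ and $\langle M\rangle\le N^C$. Then w.v.h.p. $|M_u|^2\le\ell^2(\langle M\rangle_u+N^{-10})$ for all $u$.*

*(ii) Let $\mathcal N=\int\sum_wN_w\,d\beta_w$ be an $N\times N$ matrix martingale with $\|\sum_wN_w^*N_w\|\le v$ and $\|\sum_wN_wN_w^*\|\le v$. Then*
$$\mathbb P\Big(\sup_{u\le T}\|\mathcal N_u\|\ge x\Big)\le2Ne^{-x^2/2vT}.$$

*Proof.* For (i), apply the exponential martingale inequality on each of the $\mathcal O(\ell)$ dyadic ranges of $\langle M\rangle$.

Part (ii) is a continuous version of the matrix Freedman inequality [22]. Let $\mathcal N'$ be the Hermitian dilation of $\mathcal N$. For Hermitian $X,Y$, the second derivative of $\operatorname{Tr}e^{X+tY}$ at $t=0$ is at most $\operatorname{Tr}(e^XY^2)$. By Itô's formula, $e^{-\lambda^2vu/2}\operatorname{Tr}e^{\lambda\mathcal N'_u}$ is a supermartingale. Use the maximal inequality with $\lambda=x/vT$. ∎

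**Theorem A.2** (Landon, Sosoe and Yau [17, Theorem 2.2]). *Fix $\delta>0$, and suppose that*
$$n^{-1+\delta}\le\mathfrak g\le n^{-\delta},\qquad \mathfrak G\le n^{-\delta},\qquad n^\delta\mathfrak g\le\mathfrak t\le n^{-\delta}\mathfrak G^2.$$
*Let $\mathsf V$ be a deterministic real diagonal $n\times n$ matrix with $\|\mathsf V\|\le n^C$ and*
$$c\le\operatorname{Im}m_{\mathsf V}(x+iv)\le C\qquad\text{for }|x|\le\mathfrak G,\quad \mathfrak g\le v\le10.$$
*Let $\rho_{\rm fc}$ be the density of the free convolution of the empirical eigenvalue distribution of $\mathsf V$ with the semicircle law of variance $\mathfrak t$. Let $|E|\le\mathfrak G/2$. Then the $k$-point correlation functions of $\mathsf V+\sqrt{\mathfrak t}\,\mathsf W$ at $E$, rescaled by $n\rho_{\rm fc}(E)$, agree with the rescaled correlation functions of the GOE up to $\mathcal O(n^{-c'})$, for some $c'>0$, when tested against any function in $C_c^\infty(\mathbb R^k)$.*
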